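\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cond}[thm]{Condition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cs}{\C^\times}
\newcommand{\mf}{\mathfrak}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\git}{/\!\!/}
\newcommand{\red}{/\!\!/\!\!/}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rk}{rk}
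\DeclareMathOperator{\im}{im}

\begin{document}

\title{A characterisation of quiver varieties\\ among symplectic resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Nakajima quiver varieties are the only conical symplectic resolutions that carry a tensor product structure. More precisely, suppose that a family of conical symplectic resolutions with actions of $\GL_N$ has the product formula for fixed loci that underlies the Maulik--Okounkov Yangian, and that its dimensions are given by a quadratic form. We reconstruct a quiver from the family, and show that every member is one of its quiver varieties. The proof rests on a general ADHM construction. If a simple group $G$ acts non-trivially on a conical symplectic singularity $Y$ and $\dim G\geq 5\dim Y$, then $Y$ is a Hamiltonian reduction by a group that can be read off from the action, and every projective crepant partial resolution of $Y$ is an associated Geometric Invariant Theory (GIT) quotient.
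\end{abstract}

\maketitle

\section{Introduction}

Quiver varieties, introduced by Nakajima~\cite{Nak94}, are among the few known large classes of symplectic resolutions. A finite graph with vertex set $S$ and two vectors $v,w\in\N^S$ determine a symplectic representation of $\GL(v)=\prod_s\GL(v_s)$, with moment map $\mu$. For a generic character $\theta$, the quotient
\[
\M_\theta(v,w)=\mu^{-1}(0)\git_\theta\,\GL(v)
\]
is either empty or a conical symplectic resolution. This presentation gives a great deal of control. For example, Bellamy, Craw and Schedler~\cite{BCS} use it to describe the movable cone and all projective crepant resolutions of $\M_0(v,w)$ when $\mu^{-1}(0)$ contains a simple representation.

However, the presentation is additional data, and it is not visible in the variety. This raises two questions. Which symplectic resolutions are quiver varieties? And when must a symplectic singularity have a GIT presentation that computes its birational geometry? Namikawa has answered the analogue of the first question for nilpotent orbit closures~\cite{Nam18} and for toric hyperk\"ahler varieties~\cite{Nam26}.

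We answer the first question in terms of tensor products. No gauge group, tautological bundle or moduli problem is assumed to exist; the quiver is built from the geometry, one layer of vertices at a time. To do so, we first answer the second question for every singularity whose symmetry group is large.

\subsection{The main result for quiver varieties}
The group $\GL_N$ acts on $\M_\theta(v,Nw)$, and for $N=N'+N''$ the circle that scales $\C^{N'}$ has fixed locus
\[
\bigsqcup_{v'+v''=v}\M_\theta(v',N'w)\times\M_\theta(v'',N''w).
\]
This is the \emph{tensor product structure} of quiver varieties \cite{Nak01}, \cite[Section~2.4]{MO}. Maulik and Okounkov attach $R$-matrices to any symplectic resolution with a torus action, and it is this formula that assembles them into a Yangian.

We take the formula as an axiom. For $u\in\N^k$ and $N\in\N$, let $M(u,N)$ be either empty or a conical symplectic resolution with a Hamiltonian action of $\GL_N$ that commutes with the conical action. Let $M(u,0)$ be a point for $u=0$, and empty otherwise. We call this a \emph{tensor family} if the following hold (see Condition~\ref{cond:tensor} for the precise statement):
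\begin{enumerate}
\item the circle that scales $\C^{N'}$ has fixed locus $\bigsqcup_{u'+u''=u}M(u',N')\times M(u'',N'')$, and it acts on the normal bundle with weights $\pm1$;
\item the labels $u',u''$ of the components are compatible with refining and reordering the decomposition of $\C^N$; and
\item the dimension of the non-empty members is a quadratic form in $(u,N)$.
\end{enumerate}

\begin{thm}\label{thm:introquiver}
For every tensor family, there is a finite graph, a framing vector $w$, a symplectic vector space $E$ and a linear map $(u,N)\mapsto v$ with the following property. Each non-empty member is isomorphic, as a Hamiltonian $\GL_N$-variety, to
\[
\M_\theta(v,Nw)\times(\mf{gl}_N\otimes E)
\]
for some generic $\theta$.
\end{thm}

The graph may have loops, and the second factor can be viewed as a set of loops at the framing vertex. Symplectic vector spaces are quiver varieties, and so are products of quiver varieties. We therefore obtain:

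\begin{cor}\label{cor:intro}
A conical symplectic resolution is isomorphic, as a symplectic variety, to a Nakajima quiver variety with generic stability parameter if and only if it is isomorphic to a member of a tensor family.
\end{cor}

In particular, one cannot obtain new input for the construction of Yangians in \cite{MO} by looking for other symplectic resolutions with the same formal properties.

\subsection{The main result for symplectic singularities}
The main tool is a statement about arbitrary conical symplectic singularities. We use the classical dual pairs
\begin{equation}\label{eqn:pairs}
(G,K)=(\GL(W),\GL(V)),\quad(\Sp(W),\mathrm{O}(V)),\quad(\SO(W),\Sp(V)).
\end{equation}
They act on the symplectic vector space $R$, where $R=\Hom(W,V)\oplus\Hom(V,W)$ in the first case and $R=\Hom(V,W)$ in the others. A \emph{crepant model} of $Y$ is a normal variety with a projective, birational, crepant morphism to $Y$.

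\begin{thm}\label{thm:introADHM}
Let a simple algebraic group of dimension at least $5\dim Y$ act non-trivially on a conical symplectic singularity $Y$, preserving the symplectic form and commuting with the conical action. Then the group is of classical type. If $W$ is its natural module, then there is a dual pair \eqref{eqn:pairs}, a reductive subgroup $H\subseteq K$ and an affine symplectic variety $Y'$ with a Hamiltonian action of $H$, such that:
\begin{enumerate}
\item[(i)] $Y$ is the Hamiltonian reduction $(Y'\times R)\red H$, with the given group acting only on $R$;
\item[(ii)] the crepant models of $Y$ are precisely the GIT reductions $(M'\times R)\red_{L'}H$, where $M'$ is an $H$-equivariant crepant model of $Y'$ and $L'$ is an $H$-linearised ample line bundle on $M'$;
\item[(iii)] if $Y$ has a projective crepant resolution, then so does $Y'$, and $H$ is connected.
\end{enumerate}
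\end{thm}

We prove this under the weaker hypothesis that the moment map takes values in matrices of rank at most $\frac12(\dim W-3)$; see Theorem~\ref{thm:ADHM}. The variety $Y'$ is a cone in the slightly weakened sense of Definition~\ref{def:cone}. Theorem~\ref{thm:ADHM} applies to such cones, so it can be iterated. If $Y'$ is smooth, then it is a vector space, and (ii) says that every crepant model of $Y$ arises by variation of GIT quotient.

The model for Theorem~\ref{thm:introADHM} is Howe's theory of rank~\cite{Howe}, and Li's theorem that unitary representations of small rank are theta lifts~\cite{Li}. The linear algebra is that of Kraft and Procesi~\cite{KP79,KP82}. The first step of our proof restricts $Y$ to a Slodowy slice, which is a standard operation on Hamiltonian varieties; see for example \cite{CGL}.

\subsection{On the hypotheses}
Condition (3) cannot be omitted. For any conical symplectic resolution $X$, the varieties $X^N$ with the trivial action of $\GL_N$ satisfy (1) and (2). We do not know whether the requirement on weights in (1) follows from the other conditions, and we do not claim that a single $\theta$ serves for all members of a family.

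The bound on the rank is close to the best possible for our method. The key point is that the rank of the moment map never drops along a divisor, and this fails for the cotangent bundle of the Grassmannian of $r$-planes in $\C^{2r}$.

\medskip
\noindent\textbf{Notation.} We work over $\C$, and symplectic varieties are understood in the sense of Beauville~\cite{Bea}. For a Hamiltonian $H$-variety $X$, we write $X\red H$ and $X\red_LH$ for the affine quotient and the GIT quotient of the zero fibre of the moment map. Classical Lie algebras are identified with their duals by the trace form.

\section{Background}

\subsection{Cones and crepant models}
Our induction leaves the class of conical singularities, so we enlarge it slightly.

\begin{defn}\label{def:cone}
Let $G$ be a reductive group. A \emph{graded Hamiltonian $G$-variety} is a symplectic variety with an action of $G\times\Cs$ and a $G$-equivariant moment map, such that $G$ preserves the form, and $\Cs$ scales both the form and the moment map with the same weight $d>0$. It is a \emph{$G$-cone} if it is affine and the only closed orbit of $G\times\Cs$ is a point, called the \emph{vertex}.

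For $G$ connected, a \emph{$G$-resolution} is a smooth crepant model of a $G$-cone, and its \emph{core} is the fibre over the vertex. Isomorphisms are required to be symplectic and $G$-equivariant, and to intertwine the $\Cs$-actions up to a central cocharacter of $G$.
\end{defn}

A conical symplectic singularity with a commuting symplectic action of $G$ is a $G$-cone. We use two standard facts repeatedly.

First, suppose that a reductive group $\Gamma$ has a unique closed orbit in a reduced affine scheme $X$ of finite type. Then the isotypic components of $\C[X]$ are finite-dimensional, so $\C[X]$ is the ring of $\Gamma$-finite vectors in its completion along that orbit. Equivariant formal constructions are therefore algebraic. We refer to this as \emph{algebraisation}.

Second, the action of a connected group on a symplectic variety lifts to every crepant model. Indeed, the form identifies vector fields with reflexive one-forms, these lift by \cite{GKKP}, and the lifted flows are complete by properness.

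\begin{lem}\label{lem:basic}
Let $M\to Y$ be a $G$-resolution, and let $A\subseteq G$ be a maximal torus. Then $M$ is simply connected. For any subtorus $T\subseteq A$, each component of $M^T$ contains an $A$-fixed point of the core.
\end{lem}
\begin{proof}
The cone $Y$ retracts onto its Kempf--Ness set \cite{Nee}, which is the vertex, and $\pi_1(M)\cong\pi_1(Y)$ by \cite{Tak}. By Luna's criterion \cite{Luna}, the vertex is the only closed orbit of the centraliser $Z_G(T)\times\Cs$ in $Y^T$. Each component of $M^T$ is stable under this group and has closed image in $Y$, so it meets the core. Now apply Borel's fixed point theorem.
\end{proof}

\subsection{Slices and flat factors}
For a reductive subgroup $H\subseteq K$ and a Hamiltonian $H$-variety $Y'$, write
\[
\Ind_H^KY'=(T^*K\times Y')\red H=K\times^H(\mf k^*\times_{\mf h^*}Y').
\]
We need a global and singular version of the symplectic slice theorem; compare \cite{Los}.

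\begin{lem}\label{lem:slice}
Let $X$ be an affine graded Hamiltonian $K$-variety, possibly disconnected. Suppose that $K\times\Cs$ has a unique closed orbit, and that this is a $K$-orbit $O=Kx$ on which the moment map vanishes. Let $H=K_x$.

Then $X\cong\Ind_H^KY'$ for an $H$-cone $Y'$, and every $K$-equivariant crepant model of $X$ is $\Ind_H^KM'$ for an $H$-equivariant crepant model $M'$ of $Y'$. Two such presentations with vertex $x$ differ by an element of a connected group of symplectic automorphisms commuting with $K\times\Cs$. In particular, $M'$ is unique up to isomorphism.
\end{lem}
\begin{proof}
Give the ideal of $O$ degree one and the components $\mu_\xi$ of the moment map degree two. This generates a decreasing multiplicative filtration $\mathcal F^\bullet$ of $\C[X]$, which defines the completion along $O$. Checking on generators gives $\{\mathcal F^k,\mathcal F^l\}\subseteq\mathcal F^{k+l-2}$.

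The associated graded ring $\mathrm{gr}$ has degree zero part $B=\C[O]$. The derivations $D_f=\{f,-\}$ of $\mathrm{gr}$, for $f\in B$, have degree $-2$ and commute, and $D_f\mu_\xi=-\xi f$. Since $\mf k$ spans $T_O$, for local coordinates $f_1,\dots,f_n$ on $O$ there are elements $p_1,\dots,p_n$ with $D_{f_k}p_l=\delta_{kl}$. Thus $\mathrm{gr}$ is locally a polynomial ring in the $p_l$ over the common kernel of the $D_f$. The Koszul complex $(\mathrm{gr}\otimes_B\Lambda^\bullet T_O,D)$ is its de Rham complex, so it is exact in positive degrees. By reductivity, all choices below can be made equivariantly for $K\times\Cs$.

As $O$ is smooth, there is a ring homomorphism $\phi$ from $B$ to the completion of $\C[X]$ that lifts the identity. Suppose that $\{\phi f,\phi g\}\in\mathcal F^k$ for all $f,g$, where $k\geq0$. The class of this expression in $\mathrm{gr}^k\otimes\Lambda^2T_O$ is closed by the Jacobi identity, so it equals $D\delta$ with $\delta\in\mathrm{gr}^{k+2}\otimes T_O$. Correcting $\phi$ by $-\delta$ moves the brackets into $\mathcal F^{k+1}$. In the limit, and after algebraisation, we obtain an equivariant lift $\phi\colon B\to\C[X]$ with Poisson commutative image.

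Suppose that two such lifts agree modulo $\mathcal F^k$, where $k\geq1$. Their difference gives a closed element of $\mathrm{gr}^k\otimes T_O$, so it equals $Dh$ for a $K$-invariant $h\in\mathcal F^{k+2}$ of weight $d$. The Hamiltonian flow of $h$ makes the lifts agree modulo $\mathcal F^{k+1}$. Hence they differ by an equivariant Poisson automorphism that is trivial on $\mathrm{gr}$. Such automorphisms form a unipotent algebraic group, which acts on every crepant model.

Finally, $\phi$ gives $X=K\times^HX_1$, where $X_1$ is the fibre over $x$. The vector fields $\{\phi f,-\}$ restrict to commuting vector fields on $X_1$. They depend only on $df_x\in\mf h^\perp$, and up to sign they translate the moment map by $df_x$. They therefore split off a factor $\mf h^\perp$ formally at $x$, and globally by algebraisation. So $X_1=\mf k^*\times_{\mf h^*}Y'$, where $Y'=X_1/\mf h^\perp$.

The Poisson centraliser of $\phi(B)$ is $\C[K\times^HY']$, and this gives $Y'$ a bracket. The centraliser and the $\mu_\xi$ generate $\C[X]$, so the bracket on $X$ is that of $\Ind_H^KY'$. The variety $Y'$ is smoothly equivalent to $X$, and hence is symplectic. It is an $H$-cone for any central cocharacter of $(K\times\Cs)_x$ that projects positively to $\Cs$. Every presentation of $X$ arises in this way from a lift $\phi$. The statement about crepant models follows by lifting the action of $\mf h^\perp$.
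\end{proof}

For a $G$-cone $Y$, let $U_Y$ be the tangent space at the vertex to its symplectic leaf. This is a symplectic $G\times\Cs$-module, dual to the quotient of the cotangent space by the kernel of the Poisson pairing. The next result is the equivariant form of the splitting theorem of Weinstein~\cite{Wei} and Kaledin~\cite{Kal}.

\begin{lem}\label{lem:flat}
There is a decomposition $Y\cong U_Y\times Y_0$ of $G$-cones, which induces a decomposition of every crepant model. It is unique up to a connected group of symplectic automorphisms commuting with $G\times\Cs$. Consequently, any symplectic submodule of $U_Y$ splits off as a factor, and a symplectic vector space can be cancelled from an isomorphism of $G$-resolutions.
\end{lem}
\begin{proof}
Give the ideal of the vertex degree one, and the ideal of the closure of its leaf degree two. The bracket again has degree $-2$, and $\mathrm{gr}$ is a polynomial ring on $\mathrm{gr}^1=U_Y^*$ over the centraliser of $U_Y^*$. The argument of Lemma~\ref{lem:slice} gives an equivariant lift $U_Y^*\to\C[Y]$ with constant brackets, unique up to a unipotent group of automorphisms. Its Hamiltonian flows give the decompositions. For cancellation, note that isomorphic $G\times\Cs$-modules with symplectic forms of the same weight are isometric.
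\end{proof}

\subsection{Quiver varieties}
It is convenient to treat framings as vertices. Take a finite graph with vertex set $I\sqcup S$, allowing loops and multiple edges. For $w\in\N^I$ and $v\in\N^S$, let $\M_\theta(v,w)$ be the Hamiltonian reduction by $\GL(v)$ of the space of representations of the doubled graph of dimension $(w,v)$. It carries a Hamiltonian action of $\GL(w)$. It is the product of a quiver variety in the usual sense with the vector space coming from the edges inside $I$. When $I$ is a single vertex, these are the varieties of Theorem~\ref{thm:introquiver}.

Call $\theta$ \emph{generic} if $\theta\cdot v'\neq0$ for all $0<v'\leq v$. Then $\GL(v)$ acts freely on the semistable locus, and $\M_\theta(v,w)$ is smooth, and connected if it is non-empty \cite{CB}. Each character $\eta$ gives a line bundle $L_\eta$, and these span $\Pic(\M_\theta(v,w))_\Q$ by the theorem of McGerty and Nevins \cite{MN}; see \cite[Theorem~4.2]{BCS}.

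\begin{lem}\label{lem:chamber}
Let $\theta,\eta$ be generic, and suppose that $L_\eta$ is ample on $\M_\theta(v,w)\neq\emptyset$. Then there is an isomorphism of Hamiltonian $\GL(w)$-varieties $\M_\theta(v,w)\cong\M_\eta(v,w)$ that identifies the equivariant line bundles $L_\eta$.
\end{lem}
\begin{proof}
Consider the quotients of $\mu^{-1}(\C\theta)$ with respect to $\theta$ and $\eta$. Both are smooth over the line $\C\theta$, have trivial canonical bundle, and are projective over the affine quotient. They agree away from the central fibre, because $\GL(v)$ acts freely there. Hence they are isomorphic in codimension one \cite[Theorem~3.52]{KM}. The central fibres are irreducible principal divisors, so the two bundles $L_\eta$ correspond. Both are relatively ample, so the birational map is an isomorphism. Restrict it to the central fibre.
\end{proof}

\section{Reconstructing symplectic singularities by GIT}

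\subsection{Moment maps of small rank}
Fix a dual pair \eqref{eqn:pairs} with $\dim W=N$ and $\dim V=r$, where $N\geq2r+3$. Let $G_0=G_0(W)$ be the simply connected cover of the derived group of $G$. Write points of $R$ as pairs $a\colon W\to V$, $b\colon V\to W$, where $a$ is the adjoint of $b$ in the last two cases. After normalisation, the moment maps for $G$ and $K$ are $ba$ and $-ab$. Let $R^\circ$ be the locus where $a$ and $b$ have rank $r$. We recall some linear algebra; see \cite{KP79,KP82}.

\begin{enumerate}
\item[(a)] The map $ba$ makes $R^\circ$ a $K$-torsor over the set of elements of rank $r$ in $\mf g$.
\item[(b)] The map $ab\colon R\to\mf k$ is flat, and it is smooth on $R^\circ$. In each fibre, the complement of $R^\circ$ has codimension at least $N-2r+1$. (Stratify by the ranks of $a$ and $b$.)
\item[(c)] The fibres of $R^\circ\to\mf k$ are $G_0$-orbits, by Witt's theorem. The stabiliser of $(a,b)$ is an extension of a group $G_0(\C^m)$, with $m\geq N-2r$, by a unipotent group. So it is connected and has no characters. Its Lie algebra is $\mf s_{ba}$, where $\mf s_\xi=\{\zeta\in\mf g_0\mid\zeta\xi=\xi\zeta=0\}$.
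\item[(d)] Write $W=V\oplus V\oplus W_0$, where in the last two cases $V\oplus V$ is the tensor product of $V$ with a symplectic plane. Embed $K$ diagonally in $G$. Then $R^\circ\to\mf k$ has an equivariant section, which $ba$ maps isomorphically onto a closed subvariety $\Sigma\subset\mf g$. In the first case, the section sends $\xi$ to $a=(1,0,0)$ and $b=(\xi,1,0)^t$. In the others, $b=(\pm\xi/2,1,0)^t$.
\end{enumerate}

\begin{defn}
Let $F$ be a connected reductive group. A graded Hamiltonian $G_0\times F$-variety $X$ has \emph{small rank $r$} if $N\geq2r+3$ and the moment map for $G_0$ lifts to a map $\mu\colon X\to\mf g$ whose general value has rank $r$. The lift is required to be equivariant for $G_0\times F\times\Cs$. We write $X^\circ$ for the locus where $\mu$ has rank $r$, and $\widehat X=\mu^{-1}(\Sigma)$.
\end{defn}

Set $\kappa=2$ in the first case of \eqref{eqn:pairs}, and $\kappa=1$ otherwise. A decomposition $W=W_1\oplus W_2$, orthogonal in the last two cases, is \emph{adapted} to $x$ if $W_1\subseteq\ker\mu(x)$ and $\im\mu(x)\subseteq W_2$. The \emph{moving part} of a module is the sum of its non-trivial irreducible summands.

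\begin{lem}\label{lem:codim}
Let $X$ have small rank $r$.
\begin{enumerate}
\item[(i)] If $x\in X^\circ$ and $\mu(x)=ba$, then the stabiliser of $(a,b)$ in $G_0$ fixes $x$.
\item[(ii)] For a general point $x$ and any adapted decomposition with $m=\dim W_1\geq3$, the moving part of the $G_0(W_1)$-module $T_xX$ has dimension $\kappa mr$.
\item[(iii)] The complement of $X^\circ$ has codimension at least two.
\end{enumerate}
\end{lem}
\begin{proof}
At a smooth point $x$, the Lie algebra of the stabiliser is the annihilator of the image of $d\mu_x$. For any $\xi$, the space $\mf s_\xi$ annihilates the tangent space at $\xi$ to the set of elements of the same rank. This proves (i) at smooth points. It follows everywhere by continuity, since the stabilisers in (c) form a smooth group scheme.

Let $D$ be either $X$ or a prime divisor in $X\setminus X^\circ$. Let $x\in D$ be general, and put $\rho=\rk\mu(x)$. Take an adapted decomposition, and set $L=G_0(W_1)$. If $D$ is a divisor, we can take $m\geq N-2\rho\geq5$. The Lie algebra $\mf l\subseteq\mf s_{\mu(x)}$ annihilates $d\mu(T_xD)$. If $D$ is a divisor, then $\mf l$ has no subalgebra of codimension one. So in both cases $L$ fixes $x$.

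For the same reason, $L$ fixes all nearby points of $D$ at which $\mu$ has the same kernel and image. The map that records the kernel and image has constant rank near $x$, so it embeds the moving part of $T_xD$ into the tangent space of a product of $\kappa$ Grassmannians. Hence this moving part has dimension at most $\kappa m\rho$. The same bound holds for $T_xX$, because $L$ acts trivially on the normal space to $D$.

Near $x$, the fixed locus $X^L$ is therefore smooth of codimension at most $\kappa m\rho$, and it is transverse to $D$. Choose $y\in X^L\cap X^\circ$ close to $x$. Then $\mu(y)$ commutes with $L$, so it acts on $W_1$ by a scalar $t$. The moving part of $[\mf g,\mu(y)]$ has dimension $\kappa m\rk(\mu(y)-t)\geq\kappa mr$, and it is a subquotient of $T_yX$. Thus $\rho=r$ and equality holds throughout. This proves (ii) and (iii).
\end{proof}

\subsection{The main result}

\begin{thm}\label{thm:ADHM}
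Let $Y$ be a $G_0\times F$-cone of small rank $r$. There is a reductive subgroup $J\subseteq K\times F$ that surjects onto $F$, with kernel $H\subseteq K$, and a $J$-cone $Y'$, such that:
\begin{enumerate}
\item[(i)] $Y\cong(Y'\times R)\red H$, where $G_0$ acts on $R$ with $\mu=ba$, and $F$ acts as $J/H$.
\item[(ii)] For each crepant model $M$ of $Y$, we have $\widehat M\cong\Ind_J^{K\times F}M'$ for a crepant model $M'$ of $Y'$. Each ample line bundle $L$ on $M$ determines an $H$-linearised ample line bundle $L'$ on $M'$, and $M\cong(M'\times R)\red_{L'}H$.
\item[(iii)] Conversely, $(M'\times R)\red_{L'}H$ is a crepant model of $Y$ for every $H$-equivariant crepant model $M'$ of $Y'$ and every $H$-linearised ample $L'$.
\item[(iv)] If $M$ is smooth, then $M'$ is smooth, $H$ is connected, and $L\mapsto L'$ extends to an isomorphism $\Pic(M)\cong\Pic^H(M')$.
\end{enumerate}
\end{thm}
\begin{proof}
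Let $\Cs$ act on $R$ with weights $0$ on $a$ and $d$ on $b$ in the first case. In the other cases, square the action on $Y$ if necessary, and give $b$ weight $d/2$.

Let $M$ be a crepant model of $Y$, possibly $Y$ itself. By (a), the fibre product $P=M\times_{\mf g}R^\circ$ is a $K$-torsor over $M^\circ$. By (c) and (d), the action map $G_0\times\widehat M\to P$ is smooth and surjective. The stabilisers act trivially by Lemma~\ref{lem:codim}(i), so descent gives
\begin{equation}\label{eqn:P}
P\cong\widehat M\times_{\mf k}R^\circ,
\end{equation}
with $G_0$ acting only on $R^\circ$. In particular, $K\times F\times\Cs$ acts on $\widehat M=P/G_0$.

The form $\omega_M-\omega_R$ on the smooth locus of $P$ is $G_0$-basic, because the two moment maps agree. It descends to a closed form $\widehat\omega$, so that $\omega_M=\widehat\omega+\omega_R$ on $P$. Contracting with $\mf k$ shows that $ab\colon\widehat M\to\mf k$ is a moment map for $\widehat\omega$. If $\zeta$ lies in the kernel of $\widehat\omega$, it follows that $(\zeta,0)$ is tangent to $P$ and lies in the kernel of the pullback of $\omega_M$. It is therefore tangent to a $K$-orbit. As $K$ acts freely on $R^\circ$, we get $\zeta=0$. Since $\widehat M$ is smoothly equivalent to $M^\circ$, it has rational singularities, and so it is symplectic \cite{Nam01}. For the same reason, $\widehat M\to\widehat Y$ is a crepant model.

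By (b), the scheme $\widehat Y\times_{\mf k}R$ is flat over $\widehat Y$ with normal fibres, so it is normal, and the complement of $\widehat Y\times_{\mf k}R^\circ$ has codimension at least two. Combining this with \eqref{eqn:P} and Lemma~\ref{lem:codim}(iii) gives
\[
Y\cong(\widehat Y\times R)\red K.
\]
In particular $\C[\widehat Y]^K\subseteq\C[Y]^{G_0}$, so $K\times F\times\Cs$ has a unique closed orbit in $\widehat Y$.

Let $(x,a,b)$ lie in the closed $K$-orbit over the vertex of $Y$. This orbit is stable under $G_0\times F\times\Cs$. Hence $\ker a$ and $\im b$ are $G_0$-stable, which forces $a=b=0$. So $Kx$ is closed in $\widehat Y$ and stable under $F\times\Cs$, and the moment map for $K$ vanishes on it. The moment map for $F$ is constant on $Kx$ and has positive weight, so it vanishes too. Lemma~\ref{lem:slice}, applied to $K\times F$, now provides $J=(K\times F)_x$, the cone $Y'$ and the model $M'$. Since $J$ surjects onto $F$, we have $\Ind_J^{K\times F}=\Ind_H^K$, and (i) follows.

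Let $Z=M'\times_{\mf h^*}R$ be the zero fibre of the moment map, and let $Z^\circ$ be its part over $R^\circ$. By (b) and (c), $Z$ is normal and irreducible, and $Z\setminus Z^\circ$ has codimension at least two. By \eqref{eqn:P}, $Z^\circ\to M^\circ$ is an $H$-torsor. Every line bundle on $Z^\circ$ has a unique $G_0$-linearisation. The stabilisers have no characters, so the bundle descends to $Z^\circ/G_0=M'\times_{\mf h^*}\mf k^*$, which is a vector bundle over $M'$. Therefore
\[
\Pic(M^\circ)\cong\Pic^H(Z^\circ)\cong\Pic^H(M').
\]
The image $L'$ of $L$ is its restriction to $M'\subseteq\widehat M\subseteq M$, so it is ample when $L$ is. Lemma~\ref{lem:codim}(iii), applied to $M$, gives
\begin{equation}\label{eqn:sections}
H^0(M,L^k)=H^0(M^\circ,L^k)=H^0(Z^\circ,L'^k)^H=H^0(Z,L'^k)^H.
\end{equation}
Taking $\Proj$ proves (ii).

For (iii), define $M=Z\git_{L'}H$. It is normal and projective over $Y$. Over $Y^\circ$ it equals $Z^\circ/H$, which is crepant. For sufficiently divisible $k$, the last two equalities in \eqref{eqn:sections} show that every section of $\mathcal O(k)$ over this open set extends to $M$. As $\mathcal O(k)$ is ample, the complement contains no divisor, so $M$ is crepant.

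For (iv), if $M$ is smooth then so are $\widehat M$ and $M'$, and $\Pic(M)=\Pic(M^\circ)$. The variety $M^\circ$ is simply connected by Lemmas~\ref{lem:basic} and \ref{lem:codim}(iii). It carries the connected $H$-torsor $Z^\circ$, so $H$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:introADHM}]
A general value $\xi$ of the moment map is non-zero, and its adjoint orbit has dimension at most $\dim Y$. The smallest non-zero orbits in types $G_2,F_4,E_6,E_7,E_8$ have dimensions $6,16,22,34,58$. Each exceeds a fifth of the dimension of the group, so the group is classical.

Let $r=\min_c\rk(\xi-c)$ on $W$, and suppose that $N\leq2r+2$. The dimension $z$ of the centraliser of $\xi$ in $\mf{gl}(W)$ is the sum of the squares of the parts of a partition of $N$ with largest part $N-r$. Hence $z\leq N^2/2+2$. The standard formulae for centralisers \cite[Section~6.1]{CM} show that the orbit has dimension at least
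\[
(N^2-4)/2,\qquad(N^2-4)/4,\qquad(N^2-2N-4)/4
\]
for $\mf{sl}_N$, $\mf{sp}_N$ and $\mf{so}_N$ respectively. These exceed a fifth of the dimension of the group for $N\geq3$, $N\geq4$ and $N\geq7$ respectively. The non-zero orbits of $\mf{sl}_2$ are also too large. So $N\geq2r+3$.

The eigenvalue $c$ is now unique, and it is zero for $\mf{sp}_N$ and $\mf{so}_N$. It is a rational function on $Y$ that is integral over $\C[Y]$, so it is regular. Thus $Y$ has small rank $r$ for the lift $\xi-c$, and Theorem~\ref{thm:ADHM} applies with $F$ trivial.
\end{proof}

\section{Nakajima quiver varieties}

We now prove Theorem~\ref{thm:introquiver}. The induction requires families with several framing spaces.

\subsection{Tensor families}
Let $I$ be a finite set. Let $\Pi$ be a submonoid of a lattice, such that the closed cone that it spans contains no line. We may assume that $\Pi$ generates the lattice. Let $w\colon\Pi\to\N^I$ be an additive map that is non-zero on $\Pi\setminus\{0\}$. For $\pi\in\Pi$, let $W_\pi$ be an $I$-graded vector space of dimension $w(\pi)$, let $G_\pi$ be its group of graded automorphisms, and let $M_\pi$ be a $G_\pi$-resolution. We require $M_0$ to be a point.

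By an \emph{idempotent} we mean a graded projector $e$ on $W_\pi$. We write $M_\pi^e$ for the fixed locus of the circle $t\mapsto te+(1-e)$, and say that $e$ \emph{fixes} the points of this locus. The collection $(M_\pi)$ is a \emph{tensor family} if it satisfies:

\begin{cond}\label{cond:tensor}
\leavevmode
\begin{enumerate}
\item For each idempotent $e$, the circle acts on the normal bundle of $M_\pi^e$ with weights $\pm1$, and
\[
M_\pi^e\cong\bigsqcup_{\pi'+\pi''=\pi,\ w(\pi')=\rk e}M_{\pi'}\times M_{\pi''}.
\]
On each component, this is an isomorphism of resolutions for the centraliser $G_{\pi'}\times G_{\pi''}$ of $e$.
\item Define the \emph{label} $\lambda(z,e)=\pi'$ for $z$ in the component indexed by $\pi'$. Labels are $G_\pi$-invariant and are preserved by the isomorphisms in \emph{(1)}. If orthogonal idempotents $e,f$ both fix $z$, then $\lambda(z,e+f)=\lambda(z,e)+\lambda(z,f)$.
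\item The function $\pi\mapsto\dim M_\pi$ is a quadratic form.
\end{enumerate}
\end{cond}

The families of the introduction are the conical ones with $|I|=1$, where $\Pi$ is the set of pairs $(u,N)$ such that $M(u,N)\neq\emptyset$.

\begin{example}\label{exa:quiver}
Fix a graph on $I\sqcup S$, and a vector $\theta\in\mathbb R^S$ whose entries are linearly independent over $\Q$. Such vectors exist in every chamber for every $v$. The non-empty varieties $\M_\theta(v,w)$ form a tensor family \cite[Section~2.4]{MO}. A point fixed by $e$ is a direct sum of two representations, and its label is the dimension vector of the first.
\end{example}

\begin{thm}\label{thm:tensor}
For every tensor family, there is a finite graph on a set $I\sqcup S$ and an additive map $v\colon\Pi\to\N^S$, such that each $M_\pi$ is isomorphic to $\M_\theta(v(\pi),w(\pi))$ as a Hamiltonian $G_\pi$-variety, for some generic $\theta$.
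\end{thm}

The proof is by induction on the rank of $\Pi$, the case $\Pi=0$ being trivial. We choose an extremal element $o\in\Pi$ and apply Theorem~\ref{thm:ADHM} to $M_{\pi+No}$ for large $N$. We then show that the resulting varieties $M'$ form a tensor family indexed by $\Pi$ modulo $o$. For example, cotangent bundles of varieties of flags of a fixed length form a tensor family, and this step shortens the flags by one.

Let $A\subseteq G_\pi$ be the diagonal torus for a graded basis of $W_\pi$. Write $\epsilon_k$ for its standard characters, and $e_k$ for the coordinate idempotents.

\begin{lem}\label{lem:roots}
The non-zero tangent weights at $A$-fixed points of $M_\pi$ have the form $\epsilon_k-\epsilon_l$. If a torus $T\subseteq G_\pi$ fixes a point $z$, then so does the torus $\widetilde T$ that scales each $T$-weight space of $W_\pi$ independently.
\end{lem}
\begin{proof}
Taking $e=1$ in (1) shows that scalars act trivially. So the coefficients of a tangent weight sum to zero, and by (1) the sum of any subset of them lies in $\{0,\pm1\}$. This proves the first claim.

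For the second, we may assume that $T\subseteq A$. The component of $M_\pi^T$ through $z$ contains an $A$-fixed point, by Lemma~\ref{lem:basic}. Its tangent weights there are zero or of the form $\epsilon_k-\epsilon_l$, and they are trivial on $T$. So they are trivial on $\widetilde T$, and $\widetilde T$ acts trivially on the component.
\end{proof}

\subsection{Removing the loops}
Call $x\in\Pi$ a \emph{letter} if $\dim W_x=1$. By (1), the components of $M_\pi^A$ correspond to the ways of writing $\pi$ as an ordered sum of letters with prescribed values of $w$. In particular, the letters generate $\Pi$.

Choose a real linear function $\ell$ that is injective on the lattice and satisfies $\ell(\pi)\geq\|\pi\|$ on $\Pi$, for some norm. Let $o$ be the letter on which $\ell$ is smallest, and let $i\in I$ be the index with $w_i(o)=1$. The function $\ell'=\ell-\ell(o)w_i$ vanishes on $o$, and there is $c>0$ with $\ell'\geq c\ell$ on all other letters. This has two consequences:
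\begin{itemize}
\item the image $\Pi'$ of $\Pi$ in the quotient lattice by $\Z o$ again spans a closed cone that contains no line; and
\item if $\pi+No$ is written as a sum of letters, then the number of letters other than $o$ is bounded independently of $N$.
\end{itemize}

\begin{lem}\label{lem:vacuum}
For $N\geq2$, the variety $M_{No}$ is a vector space, isomorphic as a $\GL_N$-module to the sum of $\dim M_o$ copies of $\mf{gl}_N$.
\end{lem}
\begin{proof}
The fixed locus $M_{No}^A\cong M_o^N$ is connected, so a linearised ample line bundle has the same weight at all $A$-fixed points. Hence $A$ acts trivially on the core $C$, and so does $\GL_N$. In particular $C\cong C_o^N$, where $C_o$ is the core of $M_o$.

By Lemma~\ref{lem:roots}, the tangent space at a point of $C$ is $\mf{sl}_N^{\oplus m}\oplus\C^t$ for some $m,t$. With $\delta=\dim M_o$, conditions (1) and (3) give
\[
m(N-1)+t=N\delta,\qquad m(N^2-1)+t=N^2\delta.
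\]
Thus $m=t=\delta$. It follows that $N\dim C_o=\dim C\leq\delta$ for every $N$, so the cores are points. Then $M_{No}$ is a smooth cone, and hence a vector space by Lemma~\ref{lem:flat}.
\end{proof}

Let $E$ be the multiplicity space of $\mf{sl}_2$ in $M_{2o}$. It is a graded symplectic vector space of dimension $\dim M_o$.

\begin{prop}\label{prop:loops}
For each $\rho\in\Pi+2o$, there is a decomposition $M_\rho\cong(\mf{gl}(W_{\rho,i})\otimes E)\times M_\rho^\flat$.
\end{prop}
\begin{proof}
Write $\rho=2o+\pi$. Choose an $A$-fixed point $z$ in the core of the component $M_{2o}\times M_\pi$, where $M_{2o}$ corresponds to the first two basis vectors. The weight space of $T_zM_\rho$ for $\alpha=\epsilon_1-\epsilon_2$ is $E$. We claim that no non-zero vector $\eta$ in this weight space annihilates all of $\C[M_\rho]$.

Consider the point $(z,z)\in M_\rho\times M_\rho\subseteq M_{2\rho}$, and number the two distinguished basis vectors of the second factor $3$ and $4$. By (2), the idempotent $e_1+\dots+e_4$ has label $4o$ at this point. So the point is $(0,z_1)$ in the component $M_{4o}\times M_{2\pi}$. Regard $\eta$ as tangent to the second factor $M_\rho$. It then has weight $\epsilon_3-\epsilon_4$, so it is tangent to the vector space $M_{4o}\times\{z_1\}$. It generates a copy of $\mf{sl}_4$ in this vector space, in which it is the matrix unit $E_{34}$.

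The plane $\{sE_{12}+tE_{34}\}$ is fixed by the idempotent that defines $M_\rho\times M_\rho$, so it lies in that component. The circle of $e_1$ scales $s$ and acts only on the first factor, while the circle of $e_3$ scales $t$ and acts only on the second. The inclusion of the plane therefore has the form $(s,t)\mapsto(c_1(s),c_2(t))$, with $c_2'(0)=\eta$. If $\eta$ annihilates $\C[M_\rho]$, then every function on $M_{2\rho}$ has zero derivative at $E_{12}$ in the direction $E_{34}$.

On the other hand, the line $\C E_{12}$ is closed in $M_{2\rho}$, so some $A$-homogeneous function $f$ on $M_{2\rho}$ is non-constant on it. Its weight is $n\alpha$ for some $n\geq1$. On the span of $E_{12},E_{14},E_{32},E_{34}$, the only monomial of this weight is $x_{12}^n$. Some translate of $f$ by $\GL_4$ therefore restricts to a non-zero multiple of $(x_{12}+x_{14}+x_{32}+x_{34})^n$. Its derivative at $E_{12}$ in the direction $E_{34}$ is non-zero. This proves the claim.

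The same claim holds for $-\alpha$. Let $U_\rho$ be the module that Lemma~\ref{lem:flat} attaches to the cone under $M_\rho$. Its dual is a subquotient of $T_z^*M_\rho$, and the claim shows that its $\alpha$-weight space is all of $E$. Since its weights are as in Lemma~\ref{lem:roots}, we obtain $\mf{sl}(W_{\rho,i})\otimes E\subseteq U_\rho$.

Now apply this to $k\rho$, and pass to the fixed component $M_\rho^k$. The block scalar matrices give a factor $E^{\oplus(k-1)}$ on which $G_\rho^k$ acts trivially. So $E^{\oplus(k-1)}$ embeds in the sum of $k$ copies of the invariant part of $U_\rho$, as a graded space. Since $k$ is arbitrary, that invariant part contains $E$. Lemma~\ref{lem:flat} completes the proof.
\end{proof}

Counting dimensions shows that $M_{No}^\flat$ is a point. By cancellation, the component of $(M_\rho^\flat)^e$ with label $\rho'$ is isomorphic to $M_{\rho'}^\flat\times M_{\rho''}^\flat$ whenever $\rho',\rho''\in\Pi+2o$. Here and below, isomorphisms supplied by Lemmas~\ref{lem:slice} and \ref{lem:flat} preserve labels, because a connected group of equivariant automorphisms preserves each component of a fixed locus.

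\subsection{Applying the main result}
The dimension of $M_\rho^\flat$ is a quadratic form $q(\rho)$ with $q(o)=0$. Define a linear function $r$ by $q(\rho+o)=q(\rho)+2r(\rho)$. Then $r(o)=0$, so $r$ is defined on $\Pi'$. Write $G_\rho=\GL(W_i)\times F$. Since scalars act trivially, $M_\rho^\flat$ is an $\SL(W_i)\times F$-resolution.

\begin{lem}\label{lem:rank}
For $\rho\in\Pi+2o$ and all large $N$, the variety $M^\flat_{\rho+No}$ has small rank $r(\rho)$, with $\mu$ the moment map for $\GL(W_i)$.
\end{lem}
\begin{proof}
The group $\GL_N$ acts trivially on the fixed component $M_\rho^\flat\times M^\flat_{No}$, and its moment map vanishes there. Let $z$ be an $A$-fixed point of this component. By Lemma~\ref{lem:roots} and a dimension count, the normal space at $z$ is the sum of $r(\rho)$ copies of $\C^N\oplus(\C^N)^*$.

Linearise the action in an analytic neighbourhood of $z$. Each nearby point $y$ is fixed by $\GL(W_1)$ for some decomposition $\C^N=W_1\oplus W_2$ with $\dim W_2=2r(\rho)$, and so is the segment from $z$ to $y$. The moment map for $\GL(W_1)$ is constant on this segment. Hence $\mu(y)$ commutes with $\GL(W_1)$ and vanishes on $W_1$. Its rank is at most $w_i(\rho)+2r(\rho)$, so the variety has small rank for large $N$. The moving part of $T_y$ under $\SL(W_1)$ has dimension $2r(\rho)\dim W_1$, and Lemma~\ref{lem:codim}(ii) shows that the rank is $r(\rho)$.
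\end{proof}

From now on, fix $\pi\in\Pi'$ and a lift $\rho\in\Pi$ with $w_i(\rho)$ large. Theorem~\ref{thm:ADHM}, applied to $M_\rho^\flat$, gives a connected group $J_\pi$ and a $J_\pi$-resolution $M'_\pi$, with
\[
\widehat M_\pi:=\widehat{M_\rho^\flat}\cong\Ind_{J_\pi}^{\widehat G}M'_\pi,\qquad\widehat G=\GL(V)\times F,\qquad\dim V=r(\pi).
\]
Here $\widehat G$ is the group of graded automorphisms of $\widehat W_\pi=V\oplus\bigoplus_{k\neq i}W_k$. By (d), it is a subgroup of $G_\rho$. The inclusion $\widehat M_\pi\subseteq M_\rho^\flat$ is $\widehat G$-equivariant, and $\GL(W_0)$ fixes $\widehat M_\pi$ pointwise.

\begin{lem}\label{lem:gauge}
The group $J_\pi$ is a product of general linear groups $\GL(W'_s)$, and $\widehat W_\pi=\bigoplus_sW'_s\otimes U_s$ for non-zero $I$-graded multiplicity spaces $U_s$.
\end{lem}
\begin{proof}
Let $T\subseteq J_\pi$ be a maximal torus, and let $z$ be a $T$-fixed point of $M'_\pi$. Apply Lemma~\ref{lem:roots} to the product of $T$ with the centre of $\GL(W_0)$. It shows that $z$ is fixed by the torus in $\widehat G$ that scales each $T$-weight space of $\widehat W_\pi$ independently. The stabiliser of $z$ in $\widehat G$ lies in $J_\pi$, so this torus is $T$. In other words, the distinct weights of $\widehat W_\pi$ form a basis of the character lattice of $T$. Every root of $J_\pi$ is a difference of two of them, because the module is faithful. As $J_\pi$ is connected, the result follows.
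\end{proof}

\begin{lem}\label{lem:product}
Up to isomorphism, $\widehat M_\pi$ is independent of the lift $\rho$, and $\widehat W_\pi\neq0$ for $\pi\neq0$. For each idempotent $e$ on $\widehat W_\pi$,
\[
\widehat M_\pi^e\cong\bigsqcup\widehat M_{\pi'}\times\widehat M_{\pi''},
\]
where the union is over all $\pi'+\pi''=\pi$ in $\Pi'$ such that $\widehat W_{\pi'}$ has graded dimension $\rk e$. The resulting labels satisfy Condition~\ref{cond:tensor}(2).
\end{lem}
\begin{proof}
Extend $e$ to $W_\rho$, using a decomposition of $W_0$ into two large summands. There are finitely many decompositions $\pi=\pi'+\pi''$, so we may assume that Lemma~\ref{lem:rank} applies to both factors of every component $M_{\rho'}^\flat\times M_{\rho''}^\flat$ of $(M_\rho^\flat)^e$. On such a component, $\mu=\mu'\oplus\mu''$.

Let $V=V'\oplus V''$ be the decomposition given by $e$. Then $\mu$ lies in $\Sigma$ if and only if $\mu'$ and $\mu''$ lie in the corresponding varieties for $V'$ and $V''$. In that case they have ranks $\dim V'$ and $\dim V''$. These ranks are at most $r(\pi')$ and $r(\pi'')$, and $r(\pi')+r(\pi'')=\dim V$. So the component meets $\widehat M_\pi$ if and only if $\dim V'=r(\pi')$, and the intersection is then $\widehat{M_{\rho'}^\flat}\times\widehat{M_{\rho''}^\flat}$. This is the required formula. Taking $e=0$ and $\rho''=No$ shows independence of the lift.

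Since $\GL(W_0)$ fixes each $z\in\widehat M_\pi$, all idempotents of rank one on $W_0$ have the same label at $z$. As $W_0$ is large, this label is $o$. So the label of $e$ in $\Pi'$ is independent of the extension, and (2) is inherited from $M_\rho$. If $\widehat W_\pi=0$, then $W_\rho=W_0$, so $\rho$ is a multiple of $o$.
\end{proof}

\begin{prop}\label{prop:induction}
The varieties $M'_\pi$, for $\pi\in\Pi'$, form a tensor family for a finite set $I'=(I\setminus\{i\})\sqcup S_1$. If $W'_s$ denote its framing spaces, then $J_\pi=H\times F$, where
\[
H=\prod_{s\in S_1}\GL(W'_s)\qquad\text{and}\qquad V=\bigoplus_{s\in I'}W'_s\otimes\C^{n_s}
\]
for integers $n_s\geq0$ that are independent of $\pi$. For $k\in I\setminus\{i\}$ we have $W'_k=W_k$.
\end{prop}
\begin{proof}
Let $e$ be an idempotent in the Lie algebra $\bigoplus\mf{gl}(W'_s)$ of $J_\pi$, and let $\Phi$ be a component of $(M'_\pi)^e$. Write $J_\pi^e$ and $\widehat G^e$ for the centralisers of $e$. Then $\Ind_{J_\pi^e}^{\widehat G^e}\Phi$ is a component of $\widehat M_\pi^e$. By projecting to $\widehat G/J_\pi$, one sees that this gives a bijection between $J_\pi$-conjugacy classes of pairs $(e,\Phi)$ and $\widehat G$-conjugacy classes of the analogous pairs for $\widehat M_\pi$. By Lemma~\ref{lem:product}, these classes are in bijection with the decompositions $\pi=\pi'+\pi''$, and
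\[
\Ind_{J_\pi^e}^{\widehat G^e}\Phi\cong\Ind_{J_{\pi'}\times J_{\pi''}}^{\widehat G^e}\big(M'_{\pi'}\times M'_{\pi''}\big).
\]
The component $\Phi$ meets the core by Lemma~\ref{lem:basic}, so its affinisation has a fixed point. Both sides are therefore presentations as in Lemma~\ref{lem:slice}. After conjugating in $\widehat G^e$, we obtain
\begin{equation}\label{eqn:newproduct}
J_\pi^e=J_{\pi'}\times J_{\pi''}\qquad\text{and}\qquad\Phi\cong M'_{\pi'}\times M'_{\pi''},
\end{equation}
compatibly with labels. The centre of $J_\pi$ is a torus, so the cocharacter chosen in Lemma~\ref{lem:slice} can be taken to project isomorphically to $\Cs$. Thus all the forms still have weight $d$.

It remains to index the factors of all the groups $J_\pi$ by a single set. Call $x\in\Pi'$ \emph{elementary} if $J_x=\Cs$, and for elementary $x,y$ write $x\sim y$ if $J_{x+y}\cong\GL_2$. By \eqref{eqn:newproduct}, the label of a primitive idempotent is elementary. Moreover, if two orthogonal primitive idempotents fix a point and have labels $x,y$ there, then they are conjugate in $J_\pi$ if and only if $x\sim y$.

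The relation $\sim$ is symmetric. It is transitive, as one sees at a point of $M'_x\times M'_y\times M'_z\subseteq M'_{x+y+z}$. It is also reflexive. Indeed, the two idempotents that define $M'_x\times M'_x\subseteq M'_{2x}$ have the same label on this component, so they are conjugate by the bijection above. We call the equivalence classes \emph{types}.

Next, suppose that a primitive idempotent $e$ has labels $x$ and $x'$ at two points of $M'_\pi$. Let $e_0$ be the idempotent of the first factor in $M'_x\times M'_\pi\subseteq M'_{x+\pi}$. Since $x\sim x$, the first point shows that $e_0$ and $e$ are conjugate. The second point then shows that $x\sim x'$.

So each factor of $J_\pi$ has a well-defined type. Distinct factors have distinct types, as one sees at a point fixed by a maximal torus. Let $w'_s(\pi)$ be the size of the factor of type $s$. By \eqref{eqn:newproduct}, $w'$ is additive. In particular, the number of types is at most the rank of $\Pi'$.

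The product formula in Condition~\ref{cond:tensor}(1) is now \eqref{eqn:newproduct}. The statement about weights is inherited from $M_\rho$, and (2) follows from Lemma~\ref{lem:product}.

The multiplicity space $U_s$ is $\widehat W_x$ for any $x$ of type $s$. Its graded dimension depends only on $s$, because conjugate idempotents have the same rank. Let $n_s$ be its dimension in degree $i$. Since $J_\pi$ surjects onto $F$, the non-zero spaces $W_k$ with $k\neq i$ are irreducible, pairwise non-isomorphic $J_\pi$-modules. This holds for every $\pi$. So each $k\neq i$ for which $w_k$ is not identically zero determines a single type $s$, with $W_k=W'_s$, and distinct $k$ give distinct types. We identify $k$ with this type, and let $S_1$ be the set of remaining types. This gives the stated form of $H$ and $V$.

Finally, Theorem~\ref{thm:ADHM} gives
\[
\dim M'_\pi=q(\rho)-2r(\rho)w_i(\rho)+2\sum_{s\in S_1}w'_s(\pi)^2.
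\]
This quadratic form is unchanged on adding $o$ to $\rho$, so (3) holds.
\end{proof}

\subsection{Reconstructing the quiver}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
The monoid $\Pi'$ has smaller rank than $\Pi$. By induction, there is a graph on $I'\sqcup S'$ and an additive map $v'$ such that each $M'_\pi$ is a quiver variety with dimension vectors $(v'(\pi),w'(\pi))$. Add the vertex $i$, and join it to each $s\in I'$ by $n_s$ edges. Set $S=S'\sqcup S_1$ and $v=(v',w'|_{S_1})$, regarded as a function on $\Pi$. Write $\M^\flat$ for the quiver varieties of this graph on $I\sqcup S$. The new edges contribute precisely the representation $R$.

Let $\rho$ be a lift of $\pi$ with $w_i(\rho)$ large. Characters of $\GL(v')$ span $\Pic(M'_\pi)_\Q$, and two $H$-linearisations of a line bundle differ by a character. By Theorem~\ref{thm:ADHM}(iv), the characters of $\GL(v)=\GL(v')\times H$ therefore span $\Pic(M_\rho^\flat)_\Q$. Ampleness is an open condition, so some generic character $\theta=(\theta',\theta_1)$ corresponds to an ample line bundle on $M_\rho^\flat$. Then $L_{\theta'}$ is ample on $M'_\pi$. By Lemma~\ref{lem:chamber}, we may take $M'_\pi$ to be the quiver variety with stability parameter $\theta'$. Theorem~\ref{thm:ADHM}(ii) and reduction in stages give
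\[
M_\rho^\flat\cong(M'_\pi\times R)\red_{L_{\theta'}\otimes\theta_1}H\cong\M^\flat_\theta(v(\rho),w(\rho)).
\]

Now let $\sigma\in\Pi$ be arbitrary, and take $\rho=\sigma+No$ with $N$ large. The fixed component $M_\sigma\times M_{No}$ of $M_\rho$ is the product of $(\mf{gl}(W_{\sigma,i})\oplus\mf{gl}_N)\otimes E$ with a fixed component $\Phi$ of $M_\rho^\flat$. Cancelling $M_{No}\cong\mf{gl}_N\otimes E$ gives
\[
M_\sigma\cong(\mf{gl}(W_{\sigma,i})\otimes E)\times\Phi,
\]
with $\GL_N$ acting trivially. By the tensor product structure of quiver varieties,
\[
\Phi\cong\M^\flat_\theta(v(\sigma)-v'',w(\sigma))\times\M^\flat_\theta(v'',w(No))
\]
for some $v''$. At a point of the second factor, the kernel of the map out of $\C^N$ and the image of the map into $\C^N$ are $\GL_N$-stable. As $N$ is large, both maps vanish. The scalars in $\GL(v'')$ then fix this representation. Since $\GL(v'')$ acts freely, $v''=0$.

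Thus $M_\sigma$ is the quiver variety $\M_\theta(v(\sigma),w(\sigma))$ for the graph obtained by adding $\frac12\dim E$ loops at the vertex $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:introquiver} and Corollary~\ref{cor:intro}]
The theorem is the case $|I|=1$ of Theorem~\ref{thm:tensor}. The framing vector records the number of edges from the vertex of $I$ to each vertex of $S$. The corollary follows from the theorem and Example~\ref{exa:quiver}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bea} A.~Beauville, \emph{Symplectic singularities}, Invent. Math. 139 (2000).

\bibitem{BCS} G.~Bellamy, A.~Craw and T.~Schedler, \emph{Birational geometry of quiver varieties and other GIT quotients}, arXiv preprint (2022).

\bibitem{CM} D.~Collingwood and W.~McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem{CB} W.~Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compositio Math. 126 (2001).

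\bibitem{CGL} P.~Crooks, R.~Goldin and Y.~Loizides, \emph{Slices for reductive group actions in algebraic and holomorphic symplectic geometry}, arXiv:2512.02956.

\bibitem{GKKP} D.~Greb, S.~Kebekus, S.~Kov\'acs and T.~Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011).

\bibitem{Howe} R.~Howe, \emph{On a notion of rank for unitary representations of the classical groups}, in Harmonic analysis and group representations, Liguori, 1982.

\bibitem{Kal} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{KP79} H.~Kraft and C.~Procesi, \emph{Closures of conjugacy classes of matrices are normal}, Invent. Math. 53 (1979).

\bibitem{KP82} H.~Kraft and C.~Procesi, \emph{On the geometry of conjugacy classes in classical groups}, Comment. Math. Helv. 57 (1982).

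\bibitem{Li} J.-S.~Li, \emph{On the classification of irreducible low rank unitary representations of classical groups}, Compositio Math. 71 (1989).

\bibitem{Los} I.~Losev, \emph{Symplectic slices for actions of reductive groups}, Sb. Math. 197 (2006).

\bibitem{Luna} D.~Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math. 29 (1975).

\bibitem{MO} D.~Maulik and A.~Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).

\bibitem{MN} K.~McGerty and T.~Nevins, \emph{Kirwan surjectivity for quiver varieties}, Invent. Math. 212 (2018).

\bibitem{Nak94} H.~Nakajima, \emph{Instantons on ALE spaces, quiver varieties, and Kac--Moody algebras}, Duke Math. J. 76 (1994).

\bibitem{Nak01} H.~Nakajima, \emph{Quiver varieties and tensor products}, Invent. Math. 146 (2001).

\bibitem{Nam01} Y.~Namikawa, \emph{Extension of 2-forms and symplectic varieties}, J. Reine Angew. Math. 539 (2001).

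\bibitem{Nam18} Y.~Namikawa, \emph{A characterization of nilpotent orbit closures among symplectic singularities}, Math. Ann. 370 (2018).

\bibitem{Nam26} Y.~Namikawa, \emph{Towards a characterization of toric hyperk\"ahler varieties among symplectic singularities}, Parts I and II; Part II is arXiv:2603.27454.

\bibitem{Nee} A.~Neeman, \emph{The topology of quotient varieties}, Ann. of Math. 122 (1985).

\bibitem{Tak} S.~Takayama, \emph{Local simple connectedness of resolutions of log-terminal singularities}, Internat. J. Math. 14 (2003).

\bibitem{Wei} A.~Weinstein, \emph{The local structure of Poisson manifolds}, J. Differential Geom. 18 (1983).

\end{thebibliography}

\end{document}
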